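\documentclass[journal,draftcls,onecolumn,11pt]{IEEEtran}
\usepackage{amsmath,amssymb,amsthm,cite}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newtheorem{fact}{Fact}
\newcommand{\F}{\mathbb{F}}
\newcommand{\val}{\operatorname{val}}
\newcommand{\ord}{\operatorname{ord}}

\begin{document}

\title{Computing with Faulty Gates at Constant Space and Time Overhead}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A parallel computer made entirely of unreliable logic gates is analyzed. It is proven that every $T$-step computation of a hypercube of $n$ finite-state processors, communicating along one dimension per step, can be carried out on encoded data by a circuit of width $O(n)$ and depth $O(T+\log n)$, even if an adversary corrupts a fixed fraction of the gates in every clock cycle. Under random failures, which may be data-dependent and correlated, the error probability per cycle is $2^{-\Omega(n)}$. The polylogarithmic factors are thereby removed from both the space and the time overhead of Spielman's coded computation. For an arbitrary circuit of width $w$, constant slowdown is achieved at width $w^{1+\eta}$, for any $\eta>0$, and logarithmic slowdown at width $O(w)$. The results follow from an asymptotically good code on which error reduction and the encoded NAND gate both have constant depth. The code is supported on the supersingular curves of a Hilbert modular surface, and degree reduction is performed locally by a Cartier-type operator.
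\end{abstract}

\begin{IEEEkeywords}
Coded computation, data-dependent failures, expander codes, faulty hardware, Frobenius splitting, majority logic decoding.
\end{IEEEkeywords}

\section{Introduction}

When the gates of a circuit cannot be trusted, reliability has to be paid for with additional hardware or additional time. The basic question of the field is whether this price must grow with the size of the computation.

Von Neumann \cite{vN} replaced every wire by a bundle of copies. His method, made rigorous by Dobrushin and Ortyukov \cite{DO} and Pippenger \cite{Pip}, slows the computation down by a constant factor and enlarges it by a logarithmic factor. It requires the failures to be random, since a few well-placed failures destroy a bundle. Elias \cite{Elias} asked whether block codes could replace repetition, as they do in communication, and found the nonlinear gates to be the obstacle.

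For storage the price is constant. Taylor \cite{Taylor} and Kuznetsov \cite{Kuz} built stable memories with constant redundancy from low-density parity-check (LDPC) codes. Using the expander arguments of Sipser and Spielman \cite{SS}, Chilappagari and Vasi\'c \cite{CV} showed that such memories survive a fixed fraction of worst-case failures. Brkic, Ivani\v{s} and Vasi\'c \cite{BIV} stressed that real failures depend on the data being processed. They proved that a bit-flipping decoder still corrects linearly many errors when its check nodes suffer timing failures. In all of these systems the protected information does not change.

Much less was known when the information is being computed on. G\'acs and Reif \cite{GR} simulated cellular automata in real time with polylogarithmic space overhead. The work closest to ours is that of Spielman \cite{Spi}, who took the inputs and outputs to be encoded in a code independent of the program. He simulated $T$ steps of an $n$-processor hypercube with $n\log^{O(1)}n$ processors in time $T\log^{O(1)}n$, with error probability $T\exp(-n^{1/4})$ under random failures. Recently, Anshu \emph{et al.} \cite{ABGNV} studied classical circuits under adversarial corruptions, and Breuckmann \emph{et al.} \cite{BGV} gave a quantum scheme on $N$ qudits that tolerates $N^{1-o(1)}$ corruptions per step.

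There was also evidence against constant overhead. Rachlin and Savage \cite{RS} and Krishna and Z\'emor \cite{KZ} proved that a linear code cannot combine constant rate and growing distance with constant-depth circuits for certain encoded gates. Krishna and Z\'emor asked whether robustness to many errors is compatible with constant space-time overhead, even for circuits that apply one gate per step.

The standard method for nonlinear gates comes from multiparty computation \cite{BGW,FY}. Two codewords are multiplied symbol by symbol, which gives a word of a larger code, and a \emph{degree reduction} returns it to the original code. Sparse codes that support the first step were studied by Kopparty and Tamo \cite{KT} and Golowich \emph{et al.} \cite{GTZ}. Asymptotically good locally testable ones are constructed in \cite{HDX} and in independent work of Gay and Jeronimo discussed there. Degree reduction, however, is normally a global re-encoding, whose depth grows with the block length.

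In this paper we construct an asymptotically good code on which degree reduction is local. We use it to simulate hypercube computations with constant overhead in both space and time, against a fixed fraction of worst-case failures per cycle. To our knowledge this was not known even for independent random failures. No gate and no storage element is assumed to be reliable. We then derive constant-slowdown simulations of arbitrary circuits, and answer the question of \cite{KZ} in the affirmative for computations of at least logarithmic length. The bounds of \cite{RS,KZ} do not apply because each of our messages has many encodings, and a gate may return any one of them.

Several ingredients are borrowed. The use of supersingular points for coding is due to Tsfasman, Vl\u{a}du\c{t} and Zink \cite{TVZ}, and storing derivatives along with values is the idea of multiplicity codes \cite{KSY}. The geometry we need is due to Rapoport \cite{Rap}, Bachmat and Goren \cite{BG}, and Tian and Xiao \cite{TX1,TX2}, who also apply the Hodge index theorem to the same curves. Operators that undo the Frobenius map are the subject of Frobenius splitting \cite{MR,BK}, and we produce one by separating jets, as Musta\c{t}\u{a} and Schwede do \cite{MS}. The new observation is that such an operator reduces degrees, preserves the encoded message, and can be evaluated from a bounded number of code symbols.

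The paper proceeds as follows. Section \ref{sec:prelim} collects the geometric preliminaries, and Section \ref{sec:model} describes the models of computation and failure. The code and its majority logic decoder are analyzed in Section \ref{sec:decoder}, and the encoded NAND gate in Section \ref{sec:nand}. The main result, Theorem \ref{thm:main}, is proven in Section \ref{sec:main} and applied to general circuits in Section \ref{sec:circuits}. Section \ref{sec:conclusion} discusses limitations and open problems.

\section{Preliminaries}
\label{sec:prelim}

Let $R=\mathbb{Z}[(1+\sqrt5)/2]$ and $p=13$. The primes $3$ and $p$ are inert in $R$. For $j\ge1$, let $M_j$ be the Hilbert modular surface over $\overline{\F}_p$ that classifies principally polarized abelian surfaces with real multiplication by $R$ and a symplectic full level-$3^j$ structure. Only the following known properties of these surfaces are used.

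\begin{fact}
\label{fact}
(a) \cite{Rap} Each $M_j$ is a smooth irreducible quasi-projective surface. The map $M_j\to M_1$ is a finite \'etale Galois cover with group
\[
G_j=\ker\big(\mathrm{SL}_2(R/3^j)\to\mathrm{SL}_2(R/3)\big).
\]
(b) \cite{BG}, see also \cite[Sec.~1]{TX1}, \cite[Sec.~1]{TX2}. The non-ordinary locus of $M_1$ is the union of two nonempty finite families of curves isomorphic to $\mathbb{P}^1$. Curves in the same family are disjoint, and all intersections are transversal. Each curve contains $p^2+1=170$ intersection points and has self-intersection $-2p=-26$.
\end{fact}

The group $G_j$ has order $3^{6(j-1)}$. It contains the element $\left(\begin{smallmatrix}1&3\\0&1\end{smallmatrix}\right)$, of order $3^{j-1}$.

We call the curves in (b) \emph{lines} and their intersection points \emph{crossings}. Since $\mathbb{P}^1$ is simply connected, the preimage of a line in a finite \'etale cover of $M_1$ is a disjoint union of copies of it, which we also call lines. They again have the intersection properties in (b). The \emph{graph} of the cover has a node for each line and an edge for each crossing. It is a $170$-regular bipartite multigraph, and its adjacency matrix is denoted by $A$.

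\begin{lemma}
\label{lem:exp}
The graph of a connected finite \'etale cover of $M_1$ is connected. Apart from the simple eigenvalues $\pm170$, all eigenvalues of $A$ lie in $[-26,26]$.
\end{lemma}
\begin{IEEEproof}
The cover is an open subset of a smooth projective surface, by resolution of singularities \cite{Lip}. The intersection matrix of the lines is $A-26I$. By the Hodge index theorem \cite[V.1.9]{Har}, the intersection form of a smooth projective surface is not positive definite on any two-dimensional space of real divisors. Hence $A$ has at most one eigenvalue above $26$, counted with multiplicity. In particular $170$ is simple, so the graph is connected. The spectrum of a bipartite graph is symmetric about zero.
\end{IEEEproof}

Choose a power $q$ of $p$ such that $M_1$ has a model $U$ over $\F_q$ on which every line is a copy of $\mathbb{P}^1_{\F_q}$ and every crossing is rational. Fix a crossing $z\in U$. The next lemma shows that the same field serves for the whole tower, which keeps the alphabet of the code bounded.

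\begin{lemma}
\label{lem:descent}
For every $j$ there is a finite \'etale Galois cover $X_j\to U$ over $\F_q$, with group $G_j$, whose base change to $\overline{\F}_p$ is $M_j\to M_1$, and whose lines and crossings are all defined over $\F_q$.
\end{lemma}
\begin{IEEEproof}
See Appendix A.
\end{IEEEproof}

Let $\omega$ be the canonical bundle of $U$. Choose a very ample line bundle $H$ such that $\omega\otimes H$ and $\omega^{-1}\otimes H$ are globally generated, and put
\begin{equation}
\label{eq:L}
L=\omega\otimes H^{3}.
\end{equation}
Then $L$ is very ample. Fix $s\in H^0(U,L)$ with $s(z)\ne0$, and let $m\ge1$ be the largest degree of $L$ on a line. The pullbacks of $L$ and $s$ to a cover are denoted by the same letters. From now on, a \emph{constant} is a quantity that depends only on these fixed choices, and not on $j$.

For a given $j\ge2$ we write $X=X_j$, $G=G_j$ and $k=|G|$. The set of lines of $X$ is $V$, and $N=|V|$ is a constant positive integer multiple of $k$. The points of $X$ above $z$ are labeled $z_g$, $g\in G$, so that $\gamma z_g=z_{\gamma g}$ for $\gamma\in G$.

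\section{Computation and Gate Error Models}
\label{sec:model}

\subsection{General Modeling Approach}

A \emph{circuit} is a sequence of layers, one for each clock cycle. A gate computes a Boolean function of at most two bits of the preceding layer, and each bit is read by at most two gates. Constants and identity gates count as gates, so a bit that is merely stored passes through a gate in every cycle. The \emph{width} is the size of the largest layer, and the \emph{depth} is the number of layers. A gate that \emph{fails} produces an arbitrary output. In the worst-case model the only restriction is a bound on the number of failures in each layer.

As in \cite{Spi}, inputs and outputs are encoded, in a code that does not depend on the computation. Some encoding is unavoidable, since otherwise one failure in the last layer changes the result. The computations to be protected are the following.

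\begin{definition}
A hypercube program with $n=2^d$ processors, $\kappa$-bit states and $T$ steps consists of dimensions $i_1,\dots,i_T\in\{1,\dots,d\}$ and arbitrary functions $\psi_{v,t}:\{0,1\}^{2\kappa}\to\{0,1\}^{\kappa}$, for $v\in\{0,1\}^d$ and $1\le t\le T$. At step $t$, every processor $v$ replaces its state by $\psi_{v,t}$ applied to its own state and the state of its neighbor along dimension $i_t$.
\end{definition}

The global state is regarded as $\kappa$ vectors in $\{0,1\}^n$. The rules may differ from one processor to another, and the program is a single computation in which every processor can influence every other.

\subsection{Probabilistic Data-Dependent Model}

Order the gates layer by layer. We say that failures have \emph{rate at most} $\bar\varepsilon$ if each gate fails with probability at most $\bar\varepsilon$, conditioned on the circuit input and the behavior of all earlier gates. This includes von Neumann's model. It also includes failures whose probability is determined by the present and past inputs of the gate, as in the gate-state and gate-output switching models of \cite{BIV}.

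In a layer of $W$ gates, the number of failures is then stochastically dominated by a binomial variable with parameters $W$ and $\bar\varepsilon$. The Chernoff bound gives
\begin{equation}
\label{eq:chernoff}
\Pr\{\text{more than $t$ gates of the layer fail}\}\le 2^{-t}\qquad\text{for } t\ge 2eW\bar\varepsilon .
\end{equation}
It is therefore enough to treat the worst-case model.

\section{Analysis of the Majority Logic Decoder}
\label{sec:decoder}

For a section $h$ of a power of $L$ on $X$, let $\ord_\ell h$ be its order of vanishing along a line $\ell$, with $\ord_\ell0=\infty$. Let $m\ell$ be the closed subscheme defined by the $m$-th power of the ideal of $\ell$.

\begin{definition}
The symbol of $f\in H^0(X,L)$ at a line $\ell$ is the restriction $f|_{m\ell}$. The codeword of $f$ is the list $(f|_{m\ell})_{\ell\in V}$.
\end{definition}

Two sections $f,f'$ have the same symbol at $\ell$ exactly when $\ord_\ell(f-f')\ge m$. The sheaf $L|_{m\ell}$ has a filtration whose quotients are line bundles on $\mathbb{P}^1$ of degree at most $m+26i$, for $0\le i<m$. So symbols lie in $\F_q$-vector spaces of bounded dimension, and each is stored in a constant number $\beta$ of bits. A symbol is counted as erroneous if any of its bits is wrong.

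The following lemma is the source of all locality in the paper.

\begin{lemma}
\label{lem:order}
Let $\ell\in V$.

(a) If $h\in H^0(X,L)$ and $\ord_\ell h<m$, then at most $26$ of the edges at $\ell$ lead to lines along which $h$ vanishes to order at least $m$.

(b) If $h\in H^0(X,L^2)$ vanishes to order at least $t\ge m$ along every neighbor of $\ell$, then $\ord_\ell h\ge 6t$.
\end{lemma}
\begin{IEEEproof}
Let $h$ be a nonzero section of $L^c$, and put $a_{\ell'}=\ord_{\ell'}h$. The divisor $\operatorname{div}(h)-\sum_{\ell'}a_{\ell'}\ell'$ is effective and does not contain the complete curve $\ell$, so its degree on $\ell$ is nonnegative. Since $\ell^2=-26$ and $\deg L|_\ell\le m$, we obtain
\begin{equation}
\label{eq:order}
\sum_{\ell'}A_{\ell\ell'}a_{\ell'}\le cm+26a_\ell .
\end{equation}
In (a), if there are $u$ such edges, then $um\le m+26(m-1)<27m$. In (b) we may assume $h\neq0$, and then $26a_\ell\ge170t-2m\ge168t$.
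\end{IEEEproof}

One \emph{voting round} of the decoder recomputes all symbols in parallel. The unit at $\ell$ reads the symbols at the other ends of its $170$ edges. It selects a codeword that agrees with them on the largest number of edges, with ties broken by a fixed order, and outputs the symbol of that codeword at $\ell$. The output depends on at most $170\beta$ bits, so the unit is a lookup table of constant size.

\begin{lemma}
\label{lem:vote}
(a) Distinct codewords differ in more than $N/2$ symbols.

(b) If a word differs from a codeword in $b\le N/16$ symbols, then after one voting round without failures it differs from that codeword in at most $b/3$ symbols.
\end{lemma}
\begin{IEEEproof}
(a) Let $B\neq\emptyset$ be the set of lines at which the codewords differ. By Lemma \ref{lem:order}(a), every line in $B$ has at least $144$ edges into $B$. Lemma \ref{lem:exp} gives
\[
144|B|\le \mathbf{1}_B^{\top}A\mathbf{1}_B\le 170|B|^2/N+26|B|,
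\]
so $|B|\ge118N/170$.

(b) Let $B$ and $B'$ be the sets of erroneous symbols before and after the round. Suppose that $\ell$ has fewer than $72$ edges into $B$. The correct codeword then agrees with the received symbols on more than $98$ edges at $\ell$. A codeword with a different symbol at $\ell$ agrees with the correct one on at most $26$ edges, by Lemma \ref{lem:order}(a), and hence with the received symbols on fewer than $26+72=98$ edges. Thus $\ell\notin B'$. By Lemma \ref{lem:exp},
\[
72|B'|\le \mathbf{1}_{B'}^{\top}A\mathbf{1}_B\le \frac{340|B||B'|}{N}+26\sqrt{|B||B'|}\le 22|B'|+26\sqrt{|B||B'|}.
\]
Therefore $|B'|\le(26/50)^2|B|\le|B|/3$.
\end{IEEEproof}

\section{Analysis of the Encoded NAND Gate}
\label{sec:nand}

The \emph{message} carried by a section $h\in H^0(X,L^c)$ is the vector
\[
\val(h)=\big((h/s^c)(z_g)\big)_{g\in G}\in\F_q^{G}.
\]
Multiplying sections multiplies their messages coordinatewise, and $\val(s)$ is the all-one vector. Each $z_g$ lies on a line, so the message of a section of $L$ can be read from its codeword.

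The product of two sections of $L$ is a section of $L^2$. The next lemma provides the degree reduction.

\begin{lemma}
\label{lem:phi}
There is an additive map of sheaves $\varphi:L^2\to L$ on $X$ such that

(a) $\varphi(a^qh)=a\,\varphi(h)$ for all local functions $a$ and local sections $h$;

(b) $(\varphi(h)/s)(z_g)=(h/s^2)(z_g)$ for all $g\in G$ and all sections $h$ defined near $z_g$.
\end{lemma}
\begin{IEEEproof}
See Appendix B.
\end{IEEEproof}

A model for $\varphi$ is the map on polynomials that sends $\sum_ic_ix^i$ to $\sum_ic_{qi}x^i$. It lowers the degree and keeps the value at the origin. The map in Lemma \ref{lem:phi} is built once on $U$, where only the value at $z$ has to be kept. Its pullback to $X$ then keeps all $k$ values. We first use it to show that the code has constant rate.

\begin{lemma}
\label{lem:onto}
The map $\val:H^0(X,L)\to\F_q^G$ is onto.
\end{lemma}
\begin{IEEEproof}
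The bundle $L$ is ample on $X$, because $X\to U$ is finite. Embed $X$ in a projective space by a power of $L$. For $g'\neq g$ some linear form vanishes at $z_{g'}$ and not at $z_g$. Products of such forms show that every vector in $\F_q^G$ is the message of a section of $L^c$, for some $c$ depending on $X$. It remains to lower any exponent $c\ge2$ without changing the message.

Put $t=\lceil(c-2)/q\rceil$, and multiply the section by $s^{2+qt-c}$ to get a section of $L^{2+qt}$. By Lemma \ref{lem:phi}(a), the rule $hu^q\mapsto\varphi(h)u$, where $u$ is a local generator of $L^t$, does not depend on the choice of $u$. It therefore defines a map $L^{2+qt}\to L^{1+t}$. Taking $u=s^t$ near each $z_g$ shows that this map preserves messages. Finally, $1+t\le c-1$.
\end{IEEEproof}

\begin{definition}
For $x\in\{0,1\}^G$, let $\mathcal{C}(x)\subset\{0,1\}^{\beta N}$ be the set of codewords of the sections $f\in H^0(X,L)$ with $\val(f)=x$.
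\end{definition}

By Lemmas \ref{lem:onto} and \ref{lem:vote}(a), the $2^k$ sets $\mathcal{C}(x)$ are nonempty, consist of words of length $O(k)$, and are at pairwise Hamming distance greater than $k/2$.

\begin{theorem}
\label{thm:nand}
For $f_1,f_2\in H^0(X,L)$ put $f=s-\varphi(f_1f_2)$. If $f_1$ and $f_2$ carry binary messages, then $f$ carries their coordinatewise NAND. For every line $\ell$, the symbol of $f$ at $\ell$ is determined by the symbols of $f_1$ and $f_2$ at the lines within graph distance $\rho=\lceil\log_6q\rceil$ of $\ell$.
\end{theorem}
\begin{IEEEproof}
By Lemma \ref{lem:phi}(b), $\val(f)=1-\val(f_1)\val(f_2)$, which is the first claim.

Suppose that $f_1',f_2'$ have the same symbols as $f_1,f_2$ within distance $\rho$ of $\ell$. Then
\[
h=f_1f_2-f_1'f_2'=(f_1-f_1')f_2+f_1'(f_2-f_2')
\]
vanishes to order at least $m$ along all of these lines. By Lemma \ref{lem:order}(b) and induction on $i$, it vanishes to order at least $6^im$ along all lines within distance $\rho-i$ of $\ell$. In particular $\ord_\ell h\ge qm$.

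Let $a$ be a local equation of $\ell$, and write $h=a^{qm}h'$ with $h'$ regular. Lemma \ref{lem:phi}(a) gives $\varphi(h)=a^m\varphi(h')$. Since $\varphi$ is additive, $\varphi(f_1f_2)$ and $\varphi(f_1'f_2')$ have the same symbol at $\ell$.
\end{IEEEproof}

Thus each symbol of the encoded NAND is given by a lookup table of constant size. Table entries that do not come from codewords are filled arbitrarily.

Data can also be moved within a block. Since $L$ and $s$ are pulled back from $U$, an element $\gamma\in G$ acts on sections by $\gamma f=(\gamma^{-1})^*f$, and
\begin{equation}
\label{eq:shift}
\val(\gamma f)_{\gamma g}=\val(f)_g .
\end{equation}
The symbol of $\gamma f$ at $\gamma\ell$ is determined by the symbol of $f$ at $\ell$.

\section{Guaranteed Computation under Worst-Case Gate Failures}
\label{sec:main}

A \emph{vector program} acts on registers, each of which holds a vector in $\{0,1\}^G$. An instruction writes into one register either a constant vector, or the coordinatewise NAND of two registers, or a \emph{shift} of a register by some $\gamma\in G$, which moves the entry at $g$ to $\gamma g$. We first show that vector programs can be protected at constant cost, and then that they can run hypercube programs.

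\begin{lemma}
\label{lem:vector}
There are constants $\varepsilon>0$ and $0<\delta<1/16$ with the following property. Say that a block \emph{represents} $x$ if it is within Hamming distance $\delta k$ of $\mathcal{C}(x)$. For every vector program with $\nu$ registers and $\tau$ instructions there is a circuit of width $O(\nu k)$ and depth $O(\tau)$ such that, if the input blocks represent the inputs of the program and at most $\varepsilon k$ gates fail in each layer, then the output blocks represent its outputs.
\end{lemma}
\begin{IEEEproof}
Each register is stored in one block. A constant vector $x$ is written by constant gates that produce a fixed word of $\mathcal{C}(x)$. A NAND is performed by Theorem \ref{thm:nand}, and a shift by Eq.~\eqref{eq:shift}. The other blocks pass through identity gates.

In each of these operations, and in a voting round, every output symbol depends on boundedly many input symbols and every input symbol is used boundedly often. So each is a circuit of constant depth, with width $O(k)$ per block. Since the fan-out is at most two, there is a constant $K\ge1$ such that in any of these circuits one erroneous input symbol changes at most $K$ symbols of an output block, and $u$ failures per layer change at most $Ku$ of them. Put
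\[
\delta=\frac1{48K},\qquad \varepsilon=\frac{\delta}{3K\beta},\qquad t=\lceil\log_3(6K\beta)\rceil,
\]
and follow every instruction by $t$ voting rounds on all blocks.

Suppose that the blocks of all initialized registers represent the correct vectors before an instruction. After it, each such block differs from a codeword carrying the correct new vector in at most $K(2\delta+\varepsilon)k\le k/16$ symbols. By Lemma \ref{lem:vote}(b) and $k\le N$, a faulty voting round turns $b\le k/16$ symbol errors into at most $b/3+K\varepsilon k\le k/16$ symbol errors. After $t$ rounds their number is at most
\[
3^{-t}\,\frac{k}{16}+\frac32K\varepsilon k\le\frac{\delta k}{2\beta}+\frac{\delta k}{2\beta}=\frac{\delta k}{\beta}.
\]
At most $\delta k$ bits of each block are then wrong, and the lemma follows by induction.
\end{IEEEproof}

The next lemma is the routing argument of Bene\v{s} \cite{Benes}, applied to a chain of subgroups.

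\begin{lemma}
\label{lem:route}
Any permutation of the entries of a register can be performed with $O(\log k)$ instructions and $O(1)$ registers. Only the constant vectors in the program depend on the permutation.
\end{lemma}
\begin{IEEEproof}
Since $G$ is a $3$-group, there is a chain $G=P_0>P_1>\dots>P_r=1$, with $r=\log_3k$, in which $P_{i+1}$ is normal of index $3$ in $P_i$. Fix $\gamma_i\in P_i\setminus P_{i+1}$. A \emph{stage} of level $i$ is a permutation that sends every $g$ to some $\gamma_i^cg$ with $|c|\le2$. It is computed by masking five shifts of the register with constant vectors and taking their OR, so it takes $O(1)$ instructions.

We claim that a permutation preserving every right coset of $P_i$ is the composition of a stage of level $i$, a permutation preserving every right coset of $P_{i+1}$, and another stage of level $i$. The lemma follows by applying the claim for $i=0,\dots,r-1$.

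A coset $P_ig$ is the disjoint union of $Q_c=\gamma_i^cP_{i+1}g=P_{i+1}\gamma_i^cg$, for $c=0,1,2$. It is also partitioned into the triples $\{h,\gamma_ih,\gamma_i^2h\}$, $h\in Q_0$, each of which meets every $Q_c$ once. For each entry, draw an edge from its source triple to its destination triple. This bipartite multigraph is $3$-regular, so by K\"onig's theorem it has a proper edge coloring with colors $0,1,2$. The first stage moves an entry of color $c$ to the element of $Q_c$ in its source triple. The middle permutation moves it to the element of $Q_c$ in its destination triple. The last stage moves it to its destination.
\end{IEEEproof}

Given $n=2^d\ge2$, let $j$ be the least integer for which $k=3^{6(j-1)}\ge2n$, so that $k<1458n$. Regard $\{0,1\}^n$ as a subset of $\{0,1\}^G$ by padding with zeros in a fixed way. We can now state the main result.

\begin{theorem}
\label{thm:main}
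For every hypercube program with $n$ processors, $\kappa$-bit states and $T$ steps there is a circuit of width $O_\kappa(n)$ and depth $O_\kappa(T+\log n)$ with the following property. If its $\kappa$ input blocks represent the initial state, and at most $\varepsilon k$ arbitrarily chosen gates fail in each layer, then its $\kappa$ output blocks represent the final state. Here $k=\Theta(n)$, the constant $\varepsilon>0$ is absolute, and the code depends only on $n$.
\end{theorem}
\begin{IEEEproof}
By Lemma \ref{lem:vector} it suffices to give a vector program with $O_\kappa(1)$ registers and $O_\kappa(T+\log n)$ instructions.

Let $\gamma\in G$ have order $\mu=3^{j-1}=k^{1/6}$, and put $a=\min(d,\lfloor\log_2\mu\rfloor)$. Then $a\ge1$ and $a=\Omega(\log n)$. Left multiplication by $\gamma$ splits $G$ into $k/\mu$ orbits $\{\gamma^yh:0\le y<\mu\}$. There are at least $2^{d-a}$ orbits. This is clear if $a=d$, and otherwise $2^a>\mu/2$ gives $2^{d-a}<2n/\mu\le k/\mu$.

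Divide the computation into epochs of $a$ steps, the last of which may be shorter. For each epoch choose $a$ dimensions that include all those used in it, and number them $0,\dots,a-1$. They partition the hypercube into $2^{d-a}$ subcubes, which do not communicate during the epoch. Assign a separate orbit to each subcube. Place the processor whose $a$ chosen coordinates are the binary digits of $y$ at the position $\gamma^yh$ of that orbit. The states are held in $\kappa$ registers, and the contents of unused positions are irrelevant.

In this layout, the neighbor of $y$ along the $i$-th chosen dimension is at $y+2^i$ or $y-2^i$, according to the $i$-th digit of $y$. So the states of all neighbors are obtained by shifting each register by $\gamma^{2^i}$ and $\gamma^{-2^i}$ and selecting with a constant mask. The truth tables of the rules $\psi_{v,t}$ for one step form $\kappa2^{2\kappa}$ constant vectors, and a fixed multiplexer made of NAND instructions evaluates all the rules at once. One step therefore takes $O_\kappa(1)$ instructions.

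Before each epoch, and after the last one, Lemma \ref{lem:route} moves the states to the required layout with $O_\kappa(\log n)$ instructions. A final mask clears the padding. The total number of instructions is
\[
O_\kappa\big(T+(T/a+2)\log n\big)=O_\kappa(T+\log n).
\]
\end{IEEEproof}

The number of failures is bounded only per layer, so a run may contain $\Omega(nT)$ of them. No part of the computation is hidden in the code. A message can be encoded by a fixed $\F_q$-linear right inverse of $\val$, and an output block is decoded by $O(\log n)$ reliable voting rounds followed by reading the values at the points $z_g$.

\begin{corollary}
\label{cor:random}
For every $\kappa$ there is $\bar\varepsilon>0$ such that, under data-dependent failures of rate at most $\bar\varepsilon$, the circuit of Theorem \ref{thm:main} is correct except with probability $O_\kappa(T+\log n)\,2^{-\varepsilon n}$.
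\end{corollary}
\begin{IEEEproof}
If the width is at most $c_\kappa n$, take $\bar\varepsilon=\varepsilon/(2ec_\kappa)$. Apply Eq.~\eqref{eq:chernoff} with $t=\varepsilon n$ and sum over the layers.
\end{IEEEproof}

The machine can thus compute for exponentially many cycles at constant redundancy.

\section{Results for General Circuits}
\label{sec:circuits}

An \emph{$(n,g,D)$-computation}, with $n\ge2$ and $1\le g\le n$, acts on $n$ bits for $D$ steps. In each step at most $g$ bits are overwritten simultaneously, each by an arbitrary Boolean function of any two of the $n$ bits. Neither the wiring nor the fan-out is restricted. We combine Theorem \ref{thm:main} with redundant evaluation, in the spirit of the universal networks of Meyer auf der Heide \cite{MadH}.

\begin{theorem}
\label{thm:circuits}
Every $(n,g,D)$-computation can be carried out on encoded data, in the sense of Theorem \ref{thm:main}, by a circuit that tolerates $\varepsilon n$ arbitrary failures per layer and has width $O(n)$ and depth
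\[
O\left(\frac{D\log n}{\log(2n/g)}+\log n\right).
\]
The code depends only on $n$, and the wiring only on $n$, $g$ and $D$.
\end{theorem}
\begin{IEEEproof}
We give a hypercube program with $O(1)$-bit states on $n'$ processors, where $n'$ is the least power of two with $n'\ge2n$. The first $n$ processors hold the data. All other state bits start and end at zero, and the blocks that hold only such bits are created by constant instructions.

Two standard subroutines are used \cite{Leighton}, each taking $O(\log n)$ steps along a fixed sequence of dimensions. The first performs an arbitrary permutation by the Bene\v{s} network. The second gives every processor a copy of one prescribed data bit. For this, assign to the requested bits consecutive intervals of processors, with lengths equal to the numbers of requests, and permute each bit to the start of its interval. A prefix computation, whose associative operation keeps the last non-blank value, fills the intervals. A second permutation delivers the copies.

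Let $r\ge1$ be the largest integer with $r2^r\le2n/g$. Then $2n/g<(r+1)2^{r+1}\le16^r$, so $r=\Omega(\log(2n/g))$. Divide the computation into groups of $r$ steps, adding idle steps at the end if necessary. At most $gr$ bits are overwritten in a group. The final value of each is given by a complete binary tree of depth $r$, whose nodes are Boolean functions of two arguments and whose leaves are data bits at the start of the group. Since $gr2^r\le n'$, the trees can be assigned to disjoint subcubes spanned by the first $r$ dimensions.

To simulate the group, copy the data bits to the leaves, evaluate all trees in $r$ steps, one level along each dimension, and route the values of the roots to the bits they overwrite. This takes $O(\log n)$ steps, and there are $\lceil D/r\rceil$ groups. Theorem \ref{thm:main} gives the stated bounds. The sequence of dimensions depends only on $n$, $g$ and $D$, so the computation enters the final circuit only through its constant gates.
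\end{IEEEproof}

Three cases deserve mention. Let $0<\eta<1$ be fixed.

First, if $g\le n^{1-\eta}$, the width is $O(n)$ and the depth is $O(D/\eta+\log n)$. For $D\ge\log n$ the space-time overhead is constant. The case $g=1$ is the setting of the question in \cite{KZ}.

Second, an arbitrary circuit of width $w$ and depth $D$ may be padded to $n=\lceil w^{1+\eta}\rceil$ bits. It is then simulated in width $O(w^{1+\eta})$ and depth $O(D/\eta+\log w)$, while a fixed fraction of the gates of each layer may fail.

Third, for $g=n$ the width is $O(n)$ and the depth is $O(D\log n)$. When the wiring is independent of the computation, the logarithmic cost of a single step is necessary even for reliable gates. Indeed, a fixed wiring of width $O(n)$ and depth $\tau$ supports only $2^{O(n\tau)}$ choices of gate functions, whereas each of the $n!$ permutations is a one-step computation.

\section{Conclusion}
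\label{sec:conclusion}

Reliable storage with unreliable components has long been known to require only constant redundancy. We have shown that the same is true of parallel computation on the hypercube, in time as well as in space, and under failures that may depend on the data in any way. The essential step is a degree reduction that acts locally on a good code and changes only the part of the codeword that carries no message.

The results are asymptotic and non-uniform. The constants depend on a projective embedding of a Hilbert modular surface. We have not estimated them, and we expect them to be far too large for practical use. We have proven that the lookup tables and encoded constants exist, without giving an efficient procedure for finding them.

For arbitrarily wired circuits that update all of their bits at every step, we obtain constant overhead in either space or time, but not in both. Whether both are achievable with wiring that depends on the circuit remains open. It would also be useful to have an elementary code with the properties in Lemma \ref{lem:vote} and Theorem \ref{thm:nand}.

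\section*{Appendix A (Proof of Lemma \ref{lem:descent})}

We use the standard properties of the \'etale fundamental group \cite{SGA}, with a base point above $z$. Let $Y\subset U$ be the union of the lines, and let $\overline Y$ be its base change to $\overline{\F}_p$, which is connected by Lemma \ref{lem:exp}. Put $\Gamma=\mathrm{Gal}(\overline{\F}_p/\F_q)$. The rational point $z$ gives compatible decompositions
\[
\pi_1(Y)=\pi_1(\overline Y)\rtimes\Gamma,\qquad \pi_1(U)=\pi_1(M_1)\rtimes\Gamma .
\]

A finite \'etale cover of $\overline Y$ is trivial over each line. It is therefore described by a set of sheets over each line and, at each crossing, a bijection between the sheets of the two lines through it. The lines and crossings of $Y$ are defined over $\F_q$, so the same gluing data define a cover of $Y$ whose lines and crossings are all defined over $\F_q$. Call such a cover \emph{split}. The group $\Gamma$ acts trivially on its fiber above $z$.

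Thus every finite $\pi_1(\overline Y)$-set extends to a $\pi_1(Y)$-set on which $\Gamma$ acts trivially. A commutator of an element of $\Gamma$ with an element of $\pi_1(\overline Y)$ then acts trivially on every finite $\pi_1(\overline Y)$-set, and so is the identity. Hence $\Gamma$ commutes with $\pi_1(\overline Y)$.

By Lemma \ref{lem:exp}, the preimage of $\overline Y$ in every connected finite \'etale cover of $M_1$ is connected. This means that $\pi_1(\overline Y)\to\pi_1(M_1)$ is onto. So $\Gamma$ commutes with $\pi_1(M_1)$ as well, and $\pi_1(U)=\pi_1(M_1)\times\Gamma$.

Extend the surjection $\pi_1(M_1)\to G_j$ that defines $M_j$ to $\pi_1(U)$, by making it trivial on $\Gamma$. The resulting Galois cover $X_j\to U$ has base change $M_j$. Since $\Gamma$ acts trivially on its fiber above $z$, its restriction to $Y$ is the split cover, as required. \hfill$\blacksquare$

\section*{Appendix B (Proof of Lemma \ref{lem:phi})}

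Let $F$ denote the $q$-power Frobenius morphism. An additive map $L^2\to L$ with property (a) is the same as an $\mathcal{O}$-linear map $F_*(L^2)\to L$. We first construct such a map on $U$.

Since $U$ is smooth, $F$ is finite and flat. Duality for $F$ \cite[Sec.~1.3]{BK} states that for line bundles $L_1,L_2$,
\[
\mathcal{H}om(F_*L_1,L_2)\cong F_*\big(L_1^{-1}\otimes L_2^{q}\otimes\omega^{1-q}\big).
\]
By Eq.~\eqref{eq:L}, the vector bundle $\mathcal{E}=\mathcal{H}om(F_*(L^2),L)$ is therefore isomorphic to $F_*J$, where
\[
J=L^{q-2}\otimes\omega^{1-q}=(\omega^{-1}\otimes H)\otimes H^{3q-7}.
\]

Let $\mathfrak m=(t_1,t_2)$ be the maximal ideal of the local ring at $z$. The fiber of $F_*J$ at $z$ is $J_z/(t_1^q,t_2^q)J_z$, which is a quotient of $J_z/\mathfrak m^{2q-1}J_z$. Because $H$ is very ample, the global sections of $H^c$ include all polynomials of degree at most $c$ in affine coordinates centered at $z$. They therefore map onto $H^c_z/\mathfrak m^{c+1}H^c_z$. We have $3q-7\ge2q-2$, since $q\ge13$, and $\omega^{-1}\otimes H$ has a section that does not vanish at $z$. Hence $H^0(U,\mathcal{E})=H^0(U,J)$ maps onto the fiber of $\mathcal{E}$ at $z$.

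That fiber is the space of all $\F_q$-linear maps
\[
L^2_z/(t_1^q,t_2^q)L^2_z\longrightarrow L_z/\mathfrak mL_z .
\]
One of them is $h\mapsto(h/s^2)(z)\,s(z)$. Let $\varphi_0:F_*(L^2)\to L$ be a global section of $\mathcal{E}$ that lifts it. Then $(\varphi_0(h)/s)(z)=(h/s^2)(z)$ for every section $h$ defined near $z$.

Now let $\pi:X\to U$ be the covering map. Since $\pi$ is \'etale, the square formed by $\pi$ and the Frobenius morphisms of $X$ and $U$ is Cartesian. Base change gives $\pi^*F_*(L^2)\cong F_*(\pi^*L^2)$. So $\varphi=\pi^*\varphi_0$ is an $\mathcal{O}_X$-linear map $F_*(L^2)\to L$ on $X$, which proves (a).

Concretely, this isomorphism says that any germ $h$ of $L^2$ at $z_g$ can be written as $\sum_ia_i^q\,\pi^*h_i$, where the $a_i$ are germs of functions at $z_g$ and the $h_i$ are germs of $L^2$ at $z$. Then $\varphi(h)=\sum_ia_i\,\pi^*\varphi_0(h_i)$. The point $z_g$ is rational by Lemma \ref{lem:descent}, so $a_i(z_g)^q=a_i(z_g)$, and
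\[
\frac{\varphi(h)}{s}(z_g)=\sum_ia_i(z_g)\,\frac{h_i}{s^2}(z)=\frac{h}{s^2}(z_g).
\]
This proves (b). \hfill$\blacksquare$

\end{document}
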